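\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,titlesec,hyperref}
\titleformat{\section}[block]{\Large\bfseries\filcenter}{\thesection}{1em}{}
\setenumerate{label={\rm (\roman{*})},itemsep=0em}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\A}{\mathcal A}
\newcommand{\Mx}{\mathcal M}
\newcommand{\Hone}{\mathscr H^1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wstar}{\overset{\ast}{\rightharpoonup}}
\DeclareMathOperator{\dist}{dist}
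\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{\LARGE\textbf{Compensated Compactness without constant rank:\\ the optimal range of dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\A$ be a homogeneous differential operator with constant coefficients on $\R^n$ and let $F$ be an $\A$-quasiaffine polynomial. Assuming that $\A$ has constant rank, Guerra, Rai\c{t}\u{a} and Schrecker gave conditions on $v_j$ and $\A v_j$ under which $F(v_j)$ converges weakly in the space of measures, converges weakly in $L^1$, or is bounded in the Hardy space $\Hone$. We remove the constant rank assumption in all dimensions $n\leq5$. On the Lebesgue scale the three statements hold unchanged; on the Zygmund scale only the logarithmic exponent in the Hardy bound changes, as it must. The range $n\leq 5$ is optimal: for every $n\geq6$ we give an operator for which both the convergence in measures and the Hardy bound fail, even along $\A$-free sequences. For quadratic $F$ we find the sharp logarithmic exponent, up to the endpoint, in every dimension.
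\end{abstract}

\tableofcontents

\section{Introduction}

A nonlinear function of a weakly convergent sequence need not converge to the same function of the limit. Murat and Tartar \cite{Mu78,Ta} discovered that a linear differential constraint on the sequence restores the convergence for special polynomials, the model cases being the div-curl product and the Jacobian. Coifman, Lions, Meyer and Semmes \cite{CLMS} later showed that these model quantities also belong to the Hardy space $\Hone$.

The constraints in question are given by operators
\begin{equation}\label{eq:A}
\A=\sum_{|\kappa|=l}A_\kappa\partial^\kappa,\qquad A_\kappa\in\mathrm{Lin}(\V,\mathbb W),\quad l\geq1,
\end{equation}
on $\R^n$, where $\V,\mathbb W$ are Euclidean spaces. We write $\A(\xi)=\sum A_\kappa\xi^\kappa$ and, as is customary, we suppose that
\begin{equation}\label{eq:span}
\text{the \textbf{wave cone} }\ \Lambda_\A=\bigcup_{\xi\neq0}\ker\A(\xi)\ \text{ spans }\V.
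\end{equation}
Let $F$ be a homogeneous polynomial of degree $s\geq2$ on $\V$, and let $\Phi$ be the symmetric $s$-linear form with $F(\lambda)=\Phi(\lambda,\dots,\lambda)$. We call $F$ \textbf{$\A$-quasiaffine} if
\begin{equation}\label{eq:T}
\begin{gathered}
\Phi(\lambda_1,\dots,\lambda_s)=0\text{ whenever there are a set $S$ of indices and linearly}\\
\text{dependent non-zero vectors $(\xi_i)_{i\in S}$ with $\A(\xi_i)\lambda_i=0$ for $i\in S$.}
\end{gathered}
\end{equation}
This is Tartar's necessary condition for weak continuity \cite{Ta}, obtained by testing with finite sums of plane waves. Together with \eqref{eq:span}, it forces $s\leq n$ unless $F=0$.

The operator has \textbf{constant rank} if $\rank\A(\xi)$ is the same for all $\xi\neq0$. In that case \eqref{eq:T} is sufficient for weak continuity, by a theorem of Murat \cite{Mu81}, and it agrees with the usual definition of quasiaffinity through fields on $\R^n/\mathbb Z^n$. (For other operators the periodic definition is unsuitable, as it only sees rational directions.) Under the same assumption Guerra and Rai\c{t}\u{a} \cite{GR} proved the Hardy bound for $\A$-free fields, and Guerra, Rai\c{t}\u{a} and Schrecker then obtained the following result.

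\begin{thm}[{\cite[Theorem A]{GRS}}]\label{thm:GRS}
Let $\A$ have constant rank and satisfy \eqref{eq:span}, and let $F$ be $\A$-quasiaffine of degree $s$. Let $\alpha\geq0$, let $L^r\log^\beta L_\loc\subseteq L^1_\loc$, and suppose that
\begin{equation}\label{eq:seq}
v_j\rightharpoonup v\ \text{ in }L^s\log^\alpha L_\loc(\R^n),\qquad
\A v_j\to\A v\ \text{ in }W^{-l}_\loc L^r\log^\beta L(\R^n).
\end{equation}
Then $F(v_j)\wstar F(v)$ in $\mathscr M_\loc$ if $L^r\log^\beta L_\loc\subseteq L^s_\loc$; $F(v_j)\rightharpoonup F(v)$ in $L^1_\loc$ if $F(v_j)$ is equi-integrable; and $F(v_j)$ is bounded in $\Hone_\loc$ if $\alpha\geq1$ or $L^r\log^\beta L_\loc\subseteq L^s\log^sL_\loc$.
\end{thm}

The proofs use a Helmholtz decomposition whose $L^p$ estimate is equivalent to constant rank \cite{GR2}. They therefore do not apply to the wave operator, or to many first order hyperbolic systems. Whether the conclusions survive without constant rank is asked in \cite{GR2}.

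For $s=2$ much is known: weak continuity is Tartar's quadratic theorem \cite{Ta}, and Li, McIntosh, Zhang and Wu \cite{LMZW} proved Hardy bounds under exact first order constraints by means of the \L{}ojasiewicz inequality. For $s\geq3$ there are the sufficient conditions of Rogers and Temple \cite{RT}, and results for particular operators \cite{Mul,LMM}. See \cite{HNR,CR} for recent work on the related lower semicontinuity problem. To our knowledge it was not known whether \eqref{eq:T} implies weak continuity even for cubic polynomials in dimension three.

\subsection{$\mathscr M$, $L^1$ and $\Hone$ without constant rank}

Our main result makes no assumption on the rank of $\A$.

\begin{bigthm}\label{thm:A}
Let $\A$ be any operator satisfying \eqref{eq:A} and \eqref{eq:span}, and let $F$ be $\A$-quasiaffine of degree $s$. Suppose that $n\leq5$ or that $s=2$. There is $\theta=\theta(\A,F)\in(0,1]$ such that the following hold for all $\alpha,r,\beta$ as in Theorem~\ref{thm:GRS} and all sequences satisfying \eqref{eq:seq}.
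\begin{enumerate}
\item If $L^r\log^\beta L_\loc\subseteq L^s_\loc$, then $F(v_j)\wstar F(v)$ in $\mathscr M_\loc(\R^n)$.
\item If $F(v_j)$ is locally equi-integrable, in particular if $\alpha>0$, then $F(v_j)\rightharpoonup F(v)$ in $L^1_\loc(\R^n)$.
\item If $\alpha\geq1$, or if $L^r\log^\beta L_\loc\subseteq L^s\log^\gamma L_\loc$ with
$$(s-\theta)\alpha+\theta\gamma>s,$$
then $F(v_j)$ is bounded in $\Hone_\loc(\R^n)$.
\end{enumerate}
\end{bigthm}

In particular, for $n\leq 5$ Tartar's condition is necessary and sufficient for weak continuity. On the Lebesgue scale $\theta$ disappears, and we recover \cite[Corollary B]{GRS} and the Hardy estimate of \cite{GR} with no rank condition.

\begin{bigcor}\label{cor:B}
Let $\A,F,n,s$ be as in Theorem~\ref{thm:A}. Let $s\leq q<\infty$ and $1\leq r<\infty$, and suppose that $v_j\rightharpoonup v$ in $L^q_\loc$ and $\A v_j\to\A v$ in $W^{-l,r}_\loc$. Then the conclusion of {\rm(i)} holds if $r\geq s$, that of {\rm(ii)} if $q>s$, and that of {\rm(iii)} if $\max(q,r)>s$. Moreover,
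\begin{equation}\label{eq:global}
\|F(v)\|_{\Hone(\R^n)}\leq C\|v\|^s_{L^s(\R^n)}\qquad\text{whenever }\A v=0.
\end{equation}
\end{bigcor}

\subsection{Sharpness of the dimension and of the logarithm}

The bound $n\leq5$ cannot be relaxed.

\begin{bigthm}\label{thm:C}
Let $3\leq s\leq n$ and $(n-4)(s-2)>6$; for instance, let $s=n\geq6$. There are an operator $\A$ satisfying \eqref{eq:A} and \eqref{eq:span}, an $\A$-quasiaffine $F$ of degree $s$, and smooth fields $v_j\rightharpoonup0$ in $L^s(\R^n)$ such that
$$\A v_j=0,\qquad F(v_j)\wstar\delta_0\ \text{ in }\mathscr M(\R^n),\qquad F(v_j)\text{ is unbounded in }\Hone_\loc(\R^n).$$
\end{bigthm}

Nor can the exponent $\theta$ be avoided. For a non-zero quadratic $\A$-quasiaffine $F$, let $\theta_*$ be the supremum of the $\theta$ for which there is $C$ with
\begin{equation}\label{eq:loj}
|F(\lambda)|\leq C|\A(\xi)\lambda|^\theta\qquad\text{for all }|\xi|=|\lambda|=1.
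\end{equation}

\begin{bigthm}\label{thm:D}
Let $s=2$, $F\neq0$, and let $n$ be arbitrary. Then Theorem~\ref{thm:A} holds with $\theta=\theta_*$. Conversely, if $0\leq\alpha<1$ and $(2-\theta_*)\alpha+\theta_*\gamma<2$, there are $v_j\in C_c^\infty(B_1,\V)$ such that $v_j\to0$ in $L^2\log^\alpha L$, $\A v_j\to0$ in $W^{-l}L^2\log^\gamma L$, and $F(v_j)$ is unbounded in $\Hone_\loc$.
\end{bigthm}

Every value $\theta_*=1/k$ occurs, already for $n=2$; see Example~\ref{ex:k}.

Some questions remain open. The sequence in Theorem~\ref{thm:C} concentrates, so it does not contradict (ii), and we do not know whether (ii) holds when $n\geq6$ and $s\geq3$. We do not decide (i) and (iii) for the eight pairs with $n\geq6$, $s\geq3$ and $(n-4)(s-2)\leq6$. We also do not treat equality in (iii), or find the best $\theta$ for $s\geq3$. For constant rank operators, \cite[Appendix]{GRS} allows $\theta=1$ and equality.

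The paper is arranged as follows. Theorem~\ref{thm:A} is deduced in \S\ref{sec:proof} from a multilinear estimate for functions with bounded spectrum. That estimate is proved in \S\ref{sec:multi}, by an induction over strata of interacting frequencies which is set up in \S\ref{sec:prelim}. Strata on which the frequencies interact transversally are handled by algebra. Near any other stratum, a cut-off at distance $\delta$ gains a factor $\delta$ from \eqref{eq:T} and loses the norm of a cone multiplier. We estimate these norms in \S\ref{sec:cones}; for $n\leq5$ the gain exceeds the loss. This balance is the idea of the Beurling--Pollard argument in spectral synthesis \cite{Po}. Likewise Theorem~\ref{thm:C}, proved in \S\ref{sec:sharp} together with Theorem~\ref{thm:D}, rests on the mechanism of Schwartz's counterexample to synthesis \cite{Sc}.

\section{Function spaces and semialgebraic sets}\label{sec:prelim}

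\subsection{Notation}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^n)$, $b(D)$ for the Fourier multiplier with symbol $b$, and $\Mx$ for the Hardy--Littlewood maximal operator. The \textbf{spectrum} of a function is the support of its Fourier transform. In any dimension, $\chi$ is a smooth radial function equal to $1$ on $B_1$ and supported in $B_2$. Forms on $\V$ are extended complex multilinearly. The standard harmonic analysis that we use is in \cite{St}.

For a Zygmund space $Y$, the statement $\A v\in W^{-l}_\loc Y$ means that on each ball $\A v=\sum_{|\kappa|\leq l}\partial^\kappa W_\kappa$ with $W=(W_\kappa)\in Y$. Convergence and boundedness refer to a suitable choice of $W$. For $\psi\in C_c^\infty$, the Leibniz rule then gives
\begin{equation}\label{eq:leibniz}
\A(\psi v)=\sum_{|\kappa|\leq l}\partial^\kappa(\psi_\kappa W)+\sum_{|\kappa|<l}\partial^\kappa(\psi'_\kappa v),
\end{equation}
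where the matrices $\psi_\kappa,\psi_\kappa'$ are linear combinations of derivatives of $\psi$.

Fix an even $\psi_0\in C_c^\infty(B_1)$ with $\psi_0\geq0$ and $\psi_0(0)>0$, and put $\varphi_t=t^{-n}\psi_0^s(\cdot/t)$. The norm of $f$ in $\Hone$ is $\|\sup_{t>0}|\varphi_t*f|\|_1$. Boundedness in $\Hone_\loc$ means boundedness of $\Mx_\loc f=\sup_{0<t<1}|\varphi_t*f|$ in $L^1_\loc$.

We need the decoupling inequality for the parabola.

\begin{thm}[{Bourgain--Demeter \cite[Theorem 1.1]{BD}}]\label{thm:BD}
Let $2\leq p\leq6$, $c>0$ and $0<\mu<1$. Partition $[-1,1]$ into intervals $I$ of length comparable to $\mu^{1/2}$, and let $g_I$ have spectrum in $\{\xi\in\R^2:\xi_1\in I,\ |\xi_2-\xi_1^2|\leq\mu\}$. Then
$$\Big\|\sum_I g_I\Big\|_p\leq C_c\,\mu^{-c}\Big(\sum_I\|g_I\|_p^2\Big)^{1/2}.$$
\end{thm}

By Fubini's theorem and Minkowski's inequality, this persists in $\R^n$ with the other frequencies unrestricted. Enlarging the intervals and the thickness by a factor $M$ costs a power of $M$.

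\subsection{Induction over strata}

We use the following facts; see \cite{BCR} for the first two and \cite{Pa} for the third.

\begin{enumerate}[label=(S\arabic*)]
\item Sets defined by first order formulas in semialgebraic data are semialgebraic, and choices from such sets can be made semialgebraically. A dense semialgebraic subset of a semialgebraic manifold has a complement of smaller dimension. Given finitely many semialgebraic maps on a semialgebraic set $Z$, one can remove a subset of smaller dimension so that what remains is a finite union of connected semialgebraic analytic manifolds, open in $Z$, on each of which each map is an analytic submersion onto an analytic manifold. We call these pieces \textbf{strata}.
\item (\L{}ojasiewicz.) If $f,g$ are continuous and semialgebraic on a compact semialgebraic set, and $g$ vanishes wherever $f$ does, then $|g|\leq C|f|^c$ for some $c>0$. If $Z'\subset Z$ are compact and semialgebraic, a continuous semialgebraic function on $Z\setminus Z'$ is bounded by $C(1+\dist(\cdot,Z')^{-C})$.
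\item (Puiseux's theorem with parameters.) Let $f$ be bounded and semialgebraic on $U\times(0,\tau_0)$, with $U$ open. For some $p\in\mathbb N$ and all $u_0$ in a dense open subset of $U$, the function $f(u,\tau^p)$ extends analytically to a neighbourhood of $(u_0,0)$.
\end{enumerate}

The next lemma reduces an estimate on a compact set to estimates near the generic points of its semialgebraic subsets.

\begin{lemma}\label{lem:induction}
Let $X$ be a compact semialgebraic subset of a Euclidean space. Let $[\,\cdot\,]_\eps$, $0<\eps\leq1$, be seminorms on the smooth functions with bounded derivatives, vanishing on functions which are zero near $X$, and such that for some $N$
$$[\psi]_\eps\leq C\|\psi\|_{C^N},\qquad[\psi\psi']_\eps\leq C\|\psi\|_{C^N}[\psi']_\eps.$$
Suppose that for every non-empty compact semialgebraic $Z\subset X$ there are $c,C>0$ and a semialgebraic function $M\geq1$, defined on $Z$ outside a subset of smaller dimension, with the following property:
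\begin{itemize}
\item[$(*)$] for every $z$ in the domain of $M$ and $0<\delta<1/M(z)$ there is a function $\Psi$, equal to $1$ on $\{\xi\in B(z,1/M(z)):\dist(\xi,Z)\leq\delta^2\}$, such that
$$\|\Psi\|_{C^N}\leq M(z)\delta^{-C},\qquad[\Psi]_\eps\leq M(z)\big(\delta^c+\delta^{-C}\eps^c\big)\quad\text{for all }\eps.$$
\end{itemize}
Then $[1]_\eps\leq C\eps^\theta$ for some $\theta>0$.
\end{lemma}

\begin{proof}
Call a compact semialgebraic set $Z\subset X$ a \emph{carrier} if there are $c,C>0$ such that $[\psi]_\eps\leq C\varrho^{-C}\eps^c\|\psi\|_{C^N}$ whenever $0<\varrho\leq1/2$ and $\psi$ vanishes within distance $\varrho$ of $Z$. The set $X$ is a carrier, and we must show that $\emptyset$ is one. It suffices to replace a non-empty carrier $Z$ by one of smaller dimension.

Let $Z'\subset Z$ be a compact semialgebraic set of smaller dimension outside which $M$ is defined and continuous. By (S2) there is $C_1\geq1$ such that $M(z)\leq\varrho^{-C_1}$ if $\dist(z,Z')\geq\varrho/2$. Let $\psi$ vanish within distance $\varrho$ of $Z'$, and put $\varrho_1=\varrho^{C_1}/10$. Near $X$, a partition of unity splits $\psi$ into at most $C\varrho^{-C}$ pieces $\psi_a$, supported in balls of radius $\varrho_1$.

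If the support of $\psi_a$ is further than $\varrho_1$ from $Z$, we use that $Z$ is a carrier. Otherwise the support lies in $B(z,1/M(z))$ for some $z\in Z$ with $\dist(z,Z')\geq\varrho/2$. For $\delta\leq\varrho_1$, the function $\psi_a(1-\Psi)$ vanishes within distance $\delta^2$ of $Z$. Hence
$$[\psi_a]_\eps\leq[\psi_a\Psi]_\eps+[\psi_a(1-\Psi)]_\eps\leq C\varrho^{-C}\|\psi\|_{C^N}\big(\delta^c+\delta^{-C}\eps^c\big).$$
The choice $\delta=\varrho_1\eps^{c/(2C)}$ shows that $Z'$ is a carrier.
\end{proof}

When verifying $(*)$ we may replace $Z$ by a stratum, and refine the strata finitely many times. The charts, frames and nearest point projections which we attach to $z\in Z$ are semialgebraic, with $z$ as a parameter. So, by (S1), one semialgebraic function of $z$ bounds their derivatives up to a fixed order, the inverse radii of their domains, and the inverses of the relevant non-vanishing minors. \emph{From now on $M$ denotes any such bound.} It may increase from line to line and never depends on $\delta$ or $\eps$.

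\section{Fourier multipliers near cones}\label{sec:cones}

A \textbf{family of cones} $C(t)$ consists of the fibres of a semialgebraic analytic manifold $\mathcal I\subset\R^e\times(\R^n\setminus\{0\})$, invariant under positive dilations of the second variable. We require the projection $\mathcal I\to\R^e$ to be a submersion, and the projection $\mathcal I\to\R^n$ to have constant rank. The dimension $d$ of the fibres of the latter is the \textbf{overlap} of the family. The case $e=0$ is that of a single cone. A cone is \textbf{flat} if it is locally an open subset of a linear subspace.

We work within distance $1/M$ of a point $(t_0,\xi_0)\in\mathcal I$, and write $\pi_t$ for the nearest point projection onto $C(t)$. Sums over $t$ run over the points of $\delta\mathbb Z^e$ in this neighbourhood.

\begin{lemma}\label{lem:cones}
Let $2\leq p\leq5$. For $\phi\in C_c^\infty(B(\xi_0,1/M)\times B_M)$ put $\phi_t(\xi)=\phi(\xi,(\xi-\pi_t\xi)/\delta)$. Then
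$$\Big(\sum_t\|\phi_t(D)f\|_p^p\Big)^{1/p}\leq M\|\phi\|_{C^{n+1}}\,\delta^{-d/p-\sigma}\|f\|_p,$$
where one can take
\begin{enumerate}[label={\rm(\alph*)}]
\item $\sigma=0$, if the cones are flat;
\item $\sigma=(\dim C(t)-1)(\frac12-\frac1p)$, in general;
\item some $\sigma<1/p$, if each $C(t)$ is a surface in a three-dimensional subspace and has non-vanishing second fundamental form.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalise $\|\phi\|_{C^{n+1}}=1$. By the rank theorem, each $\xi$ lies in the support of at most $M\delta^{-d}$ of the $\phi_t$. In case (a), $\phi_t$ is a bump function adapted to a box with sides $1$ and $\delta$, so its kernel has $L^1$ norm at most $M$. Interpolation between $p=2$ and $p=\infty$ proves (a).

Otherwise we make the usual decomposition $\phi_t=\sum_a\phi_{t,a}$ into $K\leq M\delta^{-(\dim C(t)-1)/2}$ sectors of aperture $\delta^{1/2}$. In each sector the cone is the graph, over a tangent space, of a $1$-homogeneous function which vanishes to second order on a ray. Thus $\phi_{t,a}$ is a bump function adapted to a box with side $1$ in the radial direction, $\delta^{1/2}$ in the other tangent directions and $\delta$ in the normal directions. As in (a), the functions $g_{t,a}=\phi_{t,a}(D)f$ satisfy
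$$\sum_{t,a}\|g_{t,a}\|_p^p\leq M\delta^{-d}\|f\|_p^p.$$
Fix $t$ and omit it. Let $\tilde\phi_a$ be slightly wider bump functions equal to $1$ on the support of $\phi_a$. The map $(g_a)\mapsto\sum_a\tilde\phi_a(D)g_a$ has norm at most $M$ from $\ell^2L^2$ to $L^2$, and at most $MK$ from $\ell^\infty L^\infty$ to $L^\infty$. Hence $\|\sum g_a\|_p\leq MK^{1-2/p}(\sum\|g_a\|_p^p)^{1/p}$, which gives (b).

For (c) we use the iteration of Pramanik and Seeger \cite{PS}. In linear coordinates on the three-dimensional subspace, the cone is $\eta_3=\eta_1h(\eta_2/\eta_1)$ with $|h''|\geq1/M$. Fix a large integer $k$ and let $\mu=\delta^{1/k}$. At the cost of a factor $M\mu^{-2}$, we confine $\eta_1$ and $\eta_2/\eta_1$ to intervals of length $\mu$.

Consider a group of adjacent sectors of total aperture $\omega=\mu^{j/2}$, where $2\leq j<k$. We have $\omega\leq\mu$ and $\delta\leq\mu\omega^2$. So, after a shear, Taylor's formula places the spectrum of the group in
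$$\{|\eta_2|\leq M\omega,\ |\eta_3-c_0\eta_2^2|\leq M\mu\omega^2\},\qquad 1/M\leq|c_0|\leq M.$$
After rescaling, Theorem~\ref{thm:BD} with $c=1/k$ decouples it into groups of aperture $\mu^{1/2}\omega$. After $k-2$ steps we reach
$$\Big\|\sum_ag_a\Big\|_p\leq M\mu^{-3}\Big(\sum_a\|g_a\|_p^2\Big)^{1/2}\leq M\mu^{-3}K^{\frac12-\frac1p}\Big(\sum_a\|g_a\|_p^p\Big)^{1/p}.$$
Thus we can take $\sigma=\frac14-\frac1{2p}+\frac3k$, which is less than $1/p$ for large $k$ because $p<6$.
\end{proof}

Let $P(\xi)$ be the orthogonal projection onto $\ker\A(\xi)$, and let $\A^\dagger(\xi)$ be the Moore--Penrose inverse. Both are analytic on any analytic manifold where the rank is constant. If $\pi$ is the nearest point projection onto such a manifold, then
\begin{equation}\label{eq:identity}
\mathrm{Id}=P(\pi\xi)+\A^\dagger(\pi\xi)\A(\xi)+\A^\dagger(\pi\xi)\big(\A(\pi\xi)-\A(\xi)\big).
\end{equation}
The following estimate takes the place of the Helmholtz decomposition.

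\begin{prop}\label{prop:linear}
Let $n\leq5$, $2\leq p\leq5$ and $R\geq1$. There are $c,C>0$ with the following property. Let $0<\eps\leq1$, and let $b\colon\R^n\to\V^*$ satisfy $\|b\|_{C^{2n+2}}\leq1$ and $|b(\xi)P(\xi)|\leq\eps$ for all $\xi$. If $f$ has spectrum in $\overline B_R$, $\|f\|_p\leq1$ and $\|\A f\|_p\leq\eps$, then $\|b(D)f\|_p\leq C\eps^c$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:induction} with $X=\overline B_R$, $N=n+1$ and $[\psi]_\eps=\sup\|(\psi b)(D)f\|_p$, the supremum being over all $b,f$ as in the statement. After stratifying, either $Z=\{0\}$, and we put $\Gamma=\{0\}$, or $Z$ lies in a conic manifold $\Gamma$ on which $\A$ has constant rank. Let $\pi$ be the projection onto $\Gamma$, and let $\Psi=\rho(\xi)\chi((\xi-\pi\xi)/\delta)$, where $\rho$ is a cut-off near $z$ at scale $1/M$.

Multiply \eqref{eq:identity} by $\Psi b(\pi\xi)$ and use Taylor's formula for $b(\xi)-b(\pi\xi)$. This gives
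$$\Psi b=\Psi\cdot(bP)(\pi\xi)+\Psi\cdot(b\A^\dagger)(\pi\xi)\A(\xi)+\delta\,\phi\big(\xi,(\xi-\pi\xi)/\delta\big),\qquad\|\phi\|_{C^{n+1}}\leq M.$$
The function $(bP)\circ\pi$ is bounded by $\eps$ in $C^0$ and by $M$ in $C^{2n+2}$, hence by $M\eps^{1/2}$ in $C^{n+1}$. So the first two terms contribute at most $M\delta^{-n-1}\eps^{1/2}$.

The last term contributes at most $M\delta^{1-\sigma}$. Here $\sigma=0$ if $\Gamma$ is open or $\{0\}$. Otherwise $\dim\Gamma\leq4$, and Lemma~\ref{lem:cones}(b) gives $\sigma\leq3(\frac12-\frac15)<1$. This proves $(*)$.
\end{proof}

\section{A multilinear estimate at a single scale}\label{sec:multi}

We call $f=(f_1,\dots,f_m)$ \textbf{$R$-admissible} if each $f_i$ has spectrum in $\overline B_R$ and the spectrum of $f_1$ does not meet $B_{1/R}$. This section proves the following result, for which \eqref{eq:span} is not needed.

\begin{thm}\label{thm:band}
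Let $\A$ be as in \eqref{eq:A} and let $\Phi$ be a symmetric $m$-linear form satisfying \eqref{eq:T}. Suppose that $m=2$, or that $3\leq m\leq5$ and $n\leq5$. For every $R\geq1$ there are $\theta\in(0,1]$ and $C$ such that, for all $R$-admissible Schwartz $f$,
\begin{equation}\label{eq:band}
\Big|\int\Phi(f_1,\dots,f_m)\Big|\leq C\|f\|_m^{m-\theta}\|\A f\|_m^\theta.
\end{equation}
\end{thm}

We first note that \eqref{eq:band} tolerates a slowly varying coefficient.

\begin{lemma}\label{lem:weight}
Suppose that \eqref{eq:band} holds with $2R$ in place of $R$. Let $f$ be bounded and $R$-admissible, and put $H=\sum_{j\leq l}|\nabla^jf|$. Let $g$ be a bounded scalar function with spectrum in $\overline B_\delta$, where $\delta\leq1/(4R)$. Suppose that $|g(x)|\leq(1+\delta|x-y|)^ag^*(y)$ for all $x,y$ and some fixed $a$. Then
$$\Big|\int g\,\Phi(f)\Big|\leq C\Big(\int H^m\Mx g^*\Big)^{1-\theta/m}\Big(\int(|\A f|+\delta H)^m\Mx g^*\Big)^{\theta/m}.$$
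\end{lemma}

\begin{proof}
Take a Schwartz function $\rho$ with spectrum in $B_1$ and $\int\rho^m=1$, and let $\rho_y(x)=\rho(\delta(x-y))$. The tuple $f^y=(\rho_ygf_1/g^*(y),\rho_yf_2,\dots,\rho_yf_m)$ is Schwartz and $2R$-admissible, and
$$\int g\,\Phi(f)=\delta^n\int g^*(y)\int\Phi(f^y)\,dx\,dy.$$
Since $g=\chi(D/\delta)g$, we have $|\nabla^jg(x)|\leq C\delta^j(1+\delta|x-y|)^ag^*(y)$. With $w_y(x)=(1+\delta|x-y|)^{-n}$, it follows that $|f^y|\leq Cw_yH$ and $|\A f^y|\leq Cw_y(|\A f|+\delta H)$. Now apply \eqref{eq:band}, H\"older's inequality in $y$, and the bound $\delta^n\int g^*(y)w_y(x)^m\,dy\leq C\Mx g^*(x)$.
\end{proof}

For $g=\chi(D/\delta)h$ one can take $g^*=C\Mx h$ and $a=n$.

\subsection{Reductions}

Let $m=2$. By \eqref{eq:T} and (S2), inequality \eqref{eq:loj} holds for some $\theta\in(0,1]$. Polarisation gives, for complex $\lambda,\lambda'$ and $1/R\leq|\xi|\leq R$,
$$|\Phi(\lambda,\lambda')|\leq C(|\lambda|+|\lambda'|)^{2-\theta}(|\A(\xi)\lambda|+|\A(-\xi)\lambda'|)^\theta.$$
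Plancherel's theorem and H\"older's inequality yield \eqref{eq:band}, with the same $\theta$.

For $m\geq3$ we argue by induction on $m+n$. Write $\xi=(\xi_1,\dots,\xi_m)\in(\R^n)^m$ and $\zeta(\xi)=\xi_1+\dots+\xi_m$, and set
$$X=\{\xi\in(\overline B_R)^m:\zeta(\xi)=0,\ |\xi_1|\geq1/R\},\qquad
[\psi]_\eps=\sup\Big|\int_{\zeta=0}\psi(\xi)\,\Phi\big(\hat f_1(\xi_1),\dots,\hat f_m(\xi_m)\big)\Big|.$$
The supremum is over the $R$-admissible Schwartz $f$ with $\|f_i\|_m\leq1$ and $\|\A f_i\|_m\leq\eps$. This class is invariant under separate translations of the $f_i$. By Fourier inversion, the seminorms therefore satisfy the hypotheses of Lemma~\ref{lem:induction} with $N=nm+1$. It remains to verify $(*)$ on each stratum $Z\subset X$. Two kinds of strata are covered by the inductive hypothesis.

\textbf{A frequency vanishes on $Z$.} Say $\xi_m=0$, and take $\Psi=\chi(\xi_m/\delta)$. Expand $\chi(D/\delta)f_m$ in a basis of $\V$. The forms obtained by freezing the last argument of $\Phi$ satisfy \eqref{eq:T}. So Lemma~\ref{lem:weight} in degree $m-1$, with the inequalities of H\"older and Bernstein and the maximal theorem, gives $[\Psi]_\eps\leq C(\eps+\delta)^\theta$.

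\textbf{All frequencies lie in a fixed hyperplane on $Z$.} Then $n\geq2$, and we may take the hyperplane to be $\mathbf e_n^\perp$. Let $\Psi=\prod_i\chi(\xi_i\cdot\mathbf e_n/\delta)$ and $g_i=\chi(D_n/\delta)f_i$. Let $\A'$ be obtained from $\A$ by deleting the terms containing $\partial_n$. Then $\|g_i\|_m\leq C$ and $\|\A'g_i\|_m\leq C(\eps+\delta)$. For small $\delta$, the restriction of $(g_i)$ to each slice $\{x_n=\text{const}\}$ is $2R$-admissible. The theorem for $\A'$ on $\R^{n-1}$, and H\"older's inequality in $x_n$, give $[\Psi]_\eps\leq C(\eps+\delta)^\theta$.

From now on $Z$ is of neither kind; by analyticity, no open subset of it is either. Refining the strata, we assume that each $\omega_i=\xi_i/|\xi_i|$ is a submersion from $Z$ onto a submanifold of the sphere, and that $\A$ has constant rank on the cone $\Gamma_i$ over that submanifold. We also assume that
$$T(z)=T_{z_1}\Gamma_1+\dots+T_{z_m}\Gamma_m$$
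has constant dimension. We call $Z$ \textbf{transversal} if $T(z)=\R^n$, and \textbf{tangential} otherwise.

\subsection{Transversal strata}

On a transversal stratum we can divide $\Phi$ by $\zeta$ to any order, however the kernels of $\A$ degenerate near the cones $\Gamma_i$.

\begin{lemma}\label{lem:division}
Let $Z$ be transversal and let $k\in\mathbb N$. For all $z$ in a dense subset of $Z$,
\begin{equation}\label{eq:division}
\Phi=\zeta(\xi)\cdot q(\xi)+\sum_{i,a}G_{ia}(\xi)\otimes b_{ia}(\xi_i)+O(|\xi-z|^k).
\end{equation}
Here $q,G_{ia},b_{ia}$ are form-valued polynomials of degree less than $k$, the covector $b_{ia}$ acts on the $i$-th argument, and $|b_{ia}(\eta)P(\eta)|\leq C|\eta-z_i|^k$ for all $\eta\in\R^n$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Consider one cone $\Gamma=\Gamma_i$, and semialgebraic analytic local coordinates $\eta=(u,w)$ in which $\Gamma=\{w=0\}$. Let $J$ be the space of $\V^*$-valued polynomials in $w$ of degree less than $k$, and let $K=\dim J$. For small $\tau>0$ the set
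$$\Sigma(u,\tau)=\{(w,\lambda):|w|\leq\tau,\ |\lambda|\leq1,\ \A(u,w)\lambda=0\}$$
is compact. It contains points $(w^j,\lambda^j)$, $1\leq j\leq K$, such that
\begin{equation}\label{eq:fekete}
\sup_{\Sigma(u,\tau)}|b(w)\lambda|\leq\sum_j|b(w^j)\lambda^j|\qquad\text{for all }b\in J.
\end{equation}
Indeed, take a basis of the space of functions $b(w)\lambda$ on $\Sigma(u,\tau)$, choose points which maximise the modulus of its evaluation determinant, and use Cramer's rule. If fewer than $K$ points are needed, add copies of $(0,0)$.

Choose the points semialgebraically in $(u,\tau)$. By (S3), after replacing $\tau$ by $\tau^p$ they are analytic functions of $(u,\tau)$ near $\tau=0$, for $u$ in a dense open set. Then $w^j$ is divisible by $\tau^p$. By analyticity, $\A(u,w^j)\lambda^j=0$ for both signs of $\tau$. Substitution defines linear maps
$$\iota(u)\colon J\to Y=\big(\R[\tau]/(\tau^{pk})\big)^K,\qquad b\mapsto\big(b(w^j)\lambda^j\big)_j,$$
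which are analytic in $u$ and have locally constant rank on a dense open set. If $b(u,w)$ is an analytic section of $\ker\iota$, then \eqref{eq:fekete} shows that, locally,
\begin{equation}\label{eq:kernel}
|b(u,w)P(u,w)|\leq C|w|^k.
\end{equation}
Since $\ker\A(\eta)$ is invariant under dilations, the construction at one point can be dilated to any point of the same ray. It is thus available on a dense open conic subset of $\Gamma_i$. As the maps $\omega_i$ are open, for a dense set of $z\in Z$ it is available at every $z_i$. Fix such a $z$, and attach the index $i$ to the objects above.

\textbf{Step 2.} Write $u=(u_1,\dots,u_m)$ and $w=(w_1,\dots,w_m)$. Let $\mathcal O$ and $\mathcal R$ be the local rings of analytic germs at $z$ in the variables $u$ and $(u,w)$ respectively. Form the tensor product
$$\iota=\iota_1\otimes\dots\otimes\iota_m\colon\ \mathcal O\otimes J_1\otimes\dots\otimes J_m\longrightarrow\mathcal Y=\mathcal O\otimes Y_1\otimes\dots\otimes Y_m.$$
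The source is an $\mathcal R$-module, by discarding the terms of degree at least $k$ in any $w_i$. So is the target: on the component with index $\mathbf j=(j_1,\dots,j_m)$, a germ $h$ acts as multiplication by $h(u,w^{\mathbf j})$, where $w^{\mathbf j}=(w_i^{j_i}(u_i,\tau_i))_i$. The map $\iota$ is $\mathcal R$-linear.

We claim that $\iota\Phi\in(\zeta)\mathcal Y$, where $(\zeta)$ is the ideal generated by the $n$ components of $\zeta$. By transversality, the map $(u,\tau_1,\dots,\tau_m)\mapsto\zeta(u,w^{\mathbf j})$ is a submersion. By \eqref{eq:T}, the analytic function $\Phi(\lambda_1^{j_1},\dots,\lambda_m^{j_m})$ vanishes on its zero set. It is therefore a combination of the components of this submersion, which proves the claim.

As $\iota$ has constant rank, $\mathcal N=\mathcal Y/\im\iota$ is a free $\mathcal O$-module of finite rank, and $w$ acts on it nilpotently. Hence $\mathcal N$ is zero, or is a Cohen--Macaulay $\mathcal R$-module with support $\{w=0\}$. In the latter case the components of $\zeta$ are part of a system of parameters for $\mathcal N$, because $\zeta$ is a submersion on $\{w=0\}$. They therefore form an $\mathcal N$-regular sequence, and the Koszul homology $H_1(\zeta;\mathcal N)$ vanishes \cite[Theorem 2.1.2, Corollary 1.6.14]{BH}. In both cases,
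$$\im\iota\cap(\zeta)\mathcal Y=(\zeta)\im\iota.$$
Thus $\Phi-\zeta\cdot q\in\ker\iota$ for some $q$. By constant rank again, $\ker\iota$ is generated by the tensor products whose $i$-th factor, for some $i$, is a section of $\ker\iota_i$. Using \eqref{eq:kernel} and passing to Taylor polynomials at $z$, we obtain \eqref{eq:division}.
\end{proof}

We now verify $(*)$ for transversal $Z$. The $b_{ia}$ can be taken linearly independent for each $i$, so their number is bounded in terms of $k$. The existence of \eqref{eq:division}, with all coefficients and constants at most $M$, is then a first order condition on $(z,M)$. By (S1), it holds outside a subset of $Z$ of smaller dimension, with $M$ semialgebraic and continuous in $z$.

Take a partition of unity at scale $\delta$, and let $\Psi$ be the sum of those members whose support is within $\delta$ of $Z\cap B(z,2/M)$. Let $\psi$ be one of these $O(\delta^{-nm})$ functions, and use \eqref{eq:division} at a point of $Z$ within $\delta$ of its support. The term $\zeta\cdot q$ contributes nothing to $[\psi]_\eps$, and the remainder contributes at most $M\delta^k$.

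For the other terms, let $\tilde\psi(\xi_i)$ be a bump function at scale $\delta$ with $\psi\tilde\psi=\psi$. The Fourier transform of $\psi G_{ia}$ has $L^1$ norm at most $M$, and Proposition~\ref{prop:linear} gives
$$\|(\tilde\psi b_{ia})(D)f_i\|_m\leq M\delta^{-2n-2}(\eps+\delta^k)^c.$$
Here $c\leq1$ does not depend on $k$. So $[\Psi]_\eps\leq M\delta^{-nm-2n-2}(\eps+\delta^k)^c$, which is $(*)$ if $k$ is large.

\subsection{Tangential strata}

On a tangential stratum we cut off to a family of products of cones. A \textbf{fibration} of $Z$ consists of a set $S\subset\{1,\dots,m\}$ and a semialgebraic submersion $t\colon Z\to\R^e$.

For $i\in S$, let $C_i(t)\subset\Gamma_i$ be the cone over the values of $\omega_i$ on the fibre $Z_t$, and put $P_i=P$. For $i\notin S$, let $C_i(t)=\R^n\setminus\{0\}$ and $P_i=\mathrm{Id}$. After refining the strata, these are families of cones, with overlaps
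$$d_i=\dim dt(\ker d\omega_i)=e+\dim C_i(t)-\dim\Gamma_i\quad(i\in S),\qquad d_i=e\quad(i\notin S).$$
Let $\sigma_i$ be exponents allowed by Lemma~\ref{lem:cones} with $p=m$, and write $\mathbf C(t)=\prod_iC_i(t)$.

\begin{lemma}\label{lem:fibration}
Property $(*)$ holds if $Z$ has a fibration such that
\begin{enumerate}[label={\rm(F\arabic*)}]
\item $\sum_i(d_i/m+\sigma_i)<1$;
\item either $(\xi_i)_{i\in S}$ is linearly dependent for all $t$ and all $\xi\in\mathbf C(t)$, or $S=\{1,\dots,m\}$ and, near $Z_t$, the map $\zeta$ is a submersion from $\mathbf C(t)$ to a linear subspace.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_t=(\pi_{1,t},\dots,\pi_{m,t})$ be the projection onto $\mathbf C(t)$. By (F1), some $d_i$ vanishes, so locally $\xi_i$ determines $t$. Hence there is a smooth map $\hat t(\xi)$ near $z$ which equals $t$ on $\mathbf C(t)$. Take $\vartheta\in C_c^\infty(\R^e)$ whose integer translates sum to $1$, and a cut-off $\rho$ near $z$. Put
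$$\Psi=\sum_{t\in\delta\mathbb Z^e}\Psi_t,\qquad\Psi_t(\xi)=\rho(\xi)\,\vartheta\Big(\frac{\hat t(\xi)-t}\delta\Big)\chi\Big(\frac{\xi-\pi_t\xi}{M\delta}\Big).$$
If $\dist(\xi,Z)\leq\delta^2$ and $|\hat t(\xi)-t|\leq C\delta$, then $|\xi-\pi_t\xi|\leq M\delta$. So $\Psi=1$ on the set required by $(*)$.

By \eqref{eq:T} and (F2), the form $\Phi(P_1(\xi_1)\,\cdot\,,\dots,P_m(\xi_m)\,\cdot\,)$ equals $\zeta\cdot q_t$ on $\mathbf C(t)$. In the first alternative $q_t=0$, and in the second $q_t$ comes from Hadamard's lemma. Insert \eqref{eq:identity}, with $\pi=\pi_{i,t}$, in each argument $i\in S$. We get
$$\Phi=\zeta(\xi)\cdot q_t(\pi_t\xi)+\sum_{i\in S}G_{i,t}(\xi)\A(\xi_i)+G_t(\xi)\cdot(\xi-\pi_t\xi),$$
where $\A(\xi_i)$ acts on the $i$-th argument, and the derivatives of the coefficients up to any fixed order are bounded by $M$. Multiply by $\Psi_t$ and sum over $t$. The first term contributes nothing to $[\Psi]_\eps$, and the second at most $M\delta^{-C}\eps$.

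The function $\hat t(\xi)-t$ is linear in $\xi-\pi_t\xi$ with smooth coefficients. So the third term becomes $\delta\sum_t\phi^t(\xi,(\xi-\pi_t\xi)/\delta)$, where the amplitudes $\phi^t(\xi,y)$ have supports and derivatives bounded by $M$, uniformly in $t$ and $\delta$. Expand each $\phi^t$ in a Fourier series, multiplied by fixed cut-offs in each pair $(\xi_i,y_i)$. The coefficients decay to any fixed order, uniformly in $t$, and each mode is a product $\prod_i\phi_i(\xi_i,y_i)$. For such a product, H\"older's inequality in $t$ and $x$ gives
$$\sum_t\int\prod_i|\phi_{i,t}(D)f_i|\leq\prod_i\Big(\sum_t\|\phi_{i,t}(D)f_i\|_m^m\Big)^{1/m}.$$
By Lemma~\ref{lem:cones}, the third term contributes at most $M\delta^{1-\sum_i(d_i/m+\sigma_i)}$. The exponent is positive by (F1).
\end{proof}

The next lemma completes the proof of Theorem~\ref{thm:band}. Its proof uses the classical description of contact loci and their focal points; cf.\ \cite{GH}.

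\begin{lemma}\label{lem:geometry}
Let $n\leq5$ and $3\leq m\leq5$. After refinement, every tangential stratum has a fibration satisfying {\rm(F1)} and {\rm(F2)}.
\end{lemma}

\begin{proof}
We refine the strata without further comment, so that all ranks are constant and each alternative below holds throughout $Z$. Unless stated otherwise, $S=\{1,\dots,m\}$.

Let $L(z)$ be the span of $z_1,\dots,z_m$, and choose a semialgebraic unit vector $\nu(z)\perp T(z)$. On $Z$ we have $\nu\cdot\xi_i=0$ and $\nu\cdot d\xi_i=0$, hence also $d\nu\cdot\xi_i=0$. Therefore
$$L\subset E:=(\R\nu+\im d\nu)^\perp,\qquad\dim E=n-1-\rank d\nu.$$
The space $E$ depends only on the value of $\nu$. Since the frequencies do not lie in a fixed hyperplane, none of $\nu$, $E$, $L$ is constant. In particular $\dim E\leq3$.

\textbf{Case 1: $\dim L=1$.} Let $t$ be coordinates on $\omega_1(Z)$. All the $C_i(t)$ are rays on one line, and $d_i=\sigma_i=0$. Both conditions hold. From now on $\dim L\geq2$.

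\textbf{Case 2: one of the maps $z\mapsto E(z)$, $z\mapsto L(z)$ has rank one.} Let $t$ be a coordinate on its image, and denote the corresponding subspaces by $U_t$. Then $C_i(t)\subset U_t$, $\dim U_t\leq3$ and $d_i\in\{0,1\}$.

If $d_i=1$, then $C_i(t)$ is open in $\Gamma_i$, so $\Gamma_i\subset\bigcap_tU_t$ by analyticity. This intersection has dimension at most two. Hence $C_i(t)$ is flat, and $d_i/m+\sigma_i=1/m$. This cannot happen for all $i$, since the frequencies would then lie in a fixed hyperplane. If $d_i=0$, then $C_i(t)$ is flat or as in Lemma~\ref{lem:cones}(c), so $d_i/m+\sigma_i<1/m$. This proves (F1).

If $m>\dim U_t$, the first alternative of (F2) holds. Otherwise $m=\dim U_t=3$ and $\dim L=2$, so $\sum_iT_{z_i}C_i(t)$ is either $U_t$ or $L$. If it is $U_t$, the second alternative holds. If it is $L$, then $L$ is locally constant on the fibres $Z_t$. The map $z\mapsto L(z)$ then has rank one, and we use it in place of $E$.

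\textbf{Case 3: the remaining case.} Now $\rank d\nu\geq2$, which forces $n=5$, $\rank d\nu=2$ and $E=L$. Let $t=(t_1,t_2)$ be coordinates on $\nu(Z)$. The cones $C_i(t)$ lie in the plane $L$, so they are flat and (F2) holds. If $\sum_id_i\leq2$, then (F1) holds too and we are done.

For $\eta\in L$ consider the symmetric $2\times2$ matrix $Q_\eta=(\eta\cdot\partial_a\partial_b\nu)_{a,b}$. Differentiating $\partial_a\nu\cdot\xi_i=0$ along $Z$ gives
\begin{equation}\label{eq:focal}
(Q_{\xi_i}\,dt)_a=-\partial_a\nu\cdot d\xi_i.
\end{equation}
On $\ker d\omega_i$ the right-hand side vanishes, so $d_i\leq\dim\ker Q_{\xi_i}$.

The quadratic form $\eta\mapsto\det Q_\eta$ is not identically zero on $L$. Otherwise, since a linear space of singular symmetric $2\times2$ matrices has dimension at most one, the $Q_\eta$ would have a common non-zero null vector. By \eqref{eq:focal}, $L$ would be stationary in that direction, and we would be in Case 2.

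So $\det Q_\eta$ has at most two roots in the projective line of $L$, counted with multiplicity, and a root with $Q_\eta=0$ is double. If $\sum_id_i\geq3$, there must therefore be indices $i\neq j$ with $\xi_i\parallel\xi_j$ and $d_i\geq1$. Being a root, $\omega_i$ is locally a function of $t$, so $\rank d\omega_i=2-d_i\leq1$.

We now change the fibration: take $S=\{i,j\}$, and let $t$ be coordinates on $\omega_i(Z)$. All the cones are flat, the overlaps of $i$ and $j$ are zero, and the others are at most one. So (F1) holds, and (F2) holds because $\xi_i\parallel\xi_j$.
\end{proof}

\section{Theorem \ref{thm:A}: continuity and Hardy bounds}\label{sec:proof}

We may assume $F\neq0$, so that $s=2$ or $s\leq n\leq5$. Let $\theta$ be such that \eqref{eq:band} holds, with $R=4$, for all forms of degree $2\leq m\leq s$ obtained from $\Phi$ by freezing arguments at basis vectors. Fix $0<\theta'<\theta$, and write $S_k=\chi(2^{-k}D)$. All three parts of Theorem~\ref{thm:A} follow from one inequality.

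\begin{prop}\label{prop:master}
For all $v\in L^s(\R^n,\V)$ and $k\in\mathbb Z$,
$$\Big|\int F(v)-F(S_kv)\Big|\leq C\|v\|_s^{s-\theta'}\big\|(4^k-\Delta)^{-l/2}\A v\big\|_s^{\theta'}.$$
\end{prop}

\begin{proof}
By scaling we take $k=0$ and $\|v\|_s=1$. Let $\eps=\|(1-\Delta)^{-l/2}\A v\|_s$, so that $\eps\leq C$. Put $u_0=S_0v$, $u_j=(S_j-S_{j-1})v$ for $j\geq1$, and $u_j=0$ for $j<0$. Set
$$H_j=\sum_{i\leq l}2^{-ij}|\nabla^iu_j|,\qquad K_j=2^{-lj}|\A u_j|.$$
Littlewood--Paley theory gives $\|(\sum H_j^2)^{1/2}\|_s\leq C$ and $\|(\sum K_j^2)^{1/2}\|_s\leq C\eps$.

Fix a large integer $J$ and let $\ell_j=\sum_{i\leq j-J}u_i$. For $j\geq1$, multilinearity writes $F(S_jv)-F(S_{j-1}v)$ as a sum of boundedly many terms
$$g\,\Phi_m(u_j,f_2,\dots,f_m),\qquad1\leq m\leq s.$$
Here $\Phi_m$ is a frozen form, each $f_i$ is $S_jv-\ell_j$ or $S_{j-1}v-\ell_j$, and $g$ is a product of $s-m$ components of $\ell_j$. The terms with $m=1$ have integral zero, since the spectra of $g$ and $u_j$ are separated.

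To the other terms we apply Lemma~\ref{lem:weight}, rescaled to frequency $2^j$, with $R=2$, $\delta=s2^{1-J}$ and $g^*=C(\Mx v)^{s-m}$. Since $m\geq2$,
$$\sum_j\int\Big(\sum_{j-J<i\leq j}H_i\Big)^m\Mx g^*\leq J^m\Big\|\Big(\sum_iH_i^2\Big)^{1/2}\Big\|_s^m\,\|\Mx g^*\|_{s/(s-m)}\leq CJ^m.$$
With $K_i$ in place of $H_i$ the bound is $CJ^m\eps^m$. H\"older's inequality in $j$ now gives
$$\Big|\int F(v)-F(S_0v)\Big|\leq CJ^s(\eps+2^{-J})^\theta.$$
Take $J=J_0+\lceil\log_2^+(1/\eps)\rceil$ with $J_0$ a large constant, or let $J\to\infty$ if $\eps=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}{\rm(i)}]
Let $\psi\in C_c^\infty$, $V_j=\psi v_j$ and $V=\psi v$. By \eqref{eq:leibniz} and Rellich's theorem, $\A V_j\to\A V$ in $W^{-l,s}(\R^n)$. Also $S_kV_j\to S_kV$ in $L^s$ for each $k$. Proposition~\ref{prop:master} yields
$$\limsup_{j\to\infty}\Big|\int\psi^s\big(F(v_j)-F(v)\big)\Big|\leq C\big\|(4^k-\Delta)^{-l/2}\A V\big\|_s^{\theta'}.$$
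The operators $(4^k-\Delta)^{-l/2}\A$ are uniformly bounded on $L^s$ and tend to zero on test functions, so the right-hand side tends to zero as $k\to\infty$. By polarisation, the functions $\psi^s$ span $C_c^\infty$. As $F(v_j)$ is bounded in $L^1_\loc$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}{\rm(ii)}]
We reduce to (i) by truncation, as in \cite{CDM,GRS}. By the Dunford--Pettis theorem, it suffices to show that $\int F(\psi v_j)\to\int F(\psi v)$ along a subsequence of any given subsequence. Let $u_j=\psi(v_j-v)$. By the biting lemma we may assume that there are sets $E_j$, with $|E_j|\to0$, such that $u_j'=u_j\mathbf 1_{E_j^c}$ is $s$-equi-integrable. Then $u_j-u_j'\to0$ in $L^q$ for $q<s$.

The operator $\mathcal T=(1-\Delta)^{-l/2}\A$ is bounded on $L^p$ for $1<p<\infty$. By \eqref{eq:leibniz}, Rellich's theorem and the weak $(1,1)$ bound for $(1-\Delta)^{-l/2}\partial^\kappa$, we have $\mathcal Tu_j\to0$ in measure. Hence $\mathcal Tu_j'\to0$ in measure.

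The sequence $\mathcal Tu_j'$ is bounded in $L^q$ for $1<q<s$. It is also $s$-equi-integrable, because $u_j'$ is the sum of a sequence bounded in $L^{2s}$ and one arbitrarily small in $L^s$. So $\mathcal Tu_j'\to0$ in $L^s$, and (i) applies to $\psi v+u_j'$. Finally,
$$F(\psi v_j)-F(\psi v+u_j')=\mathbf 1_{E_j}\psi^s\big(F(v_j)-F(v)\big)\to0\quad\text{in }L^1,$$
by the equi-integrability of $F(v_j)$.
\end{proof}

For the Hardy bound, choose $1<q<s$ so close to $s$ that $\sigma=n(\frac1q-\frac1s)<\theta'/s$. Put $\mu=\theta'/s$.

\begin{lemma}\label{lem:pointwise}
Let $0<t\leq1$, and suppose that $\A v=\sum_{|\kappa|\leq l}\partial^\kappa W_\kappa$ in $B(x,t)$. Then
$$|\varphi_t*F(v)|(x)\leq C\Mx(|v|^q)(x)^{s/q}+C\Mx(|v|^s)(x)^{1-\mu}\Mx(|W|^s)(x)^\mu.$$
If $W=0$, this holds for all $t>0$.
\end{lemma}

\begin{proof}
By rescaling we take $x=0$ and $t=1$; this multiplies $W_\kappa$ by $t^{l-|\kappa|}$. Let $a$ and $A$ be the $L^q$ and $L^s$ means of $|v|$ on $B_1$, and let $b$ be the $L^s$ mean of $|W|$. We may assume $0<a\leq A<\infty$. We must bound $\int F(V)$, where $V=\psi_0v$.

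For $k\geq0$, formula \eqref{eq:leibniz} and the theorems of Mihlin and Bernstein give $\|S_kV\|_s\leq C2^{k\sigma}a$ and
$$\|(4^k-\Delta)^{-l/2}\A V\|_s\leq C(b+2^{-k}A),\qquad\|(4^k-\Delta)^{-l/2}\A S_{k+1}V\|_s\leq C(b+2^{k(\sigma-1)}a).$$
Apply Proposition~\ref{prop:master} to $V$ and to $S_{k+1}V$, noting that $S_kS_{k+1}=S_k$:
\begin{align*}
\Big|\int F(V)-F(S_kV)\Big|&\leq CA^{s-\theta'}b^{\theta'}+C2^{-k\theta'}A^s,\\
\Big|\int F(S_{k+1}V)-F(S_kV)\Big|&\leq C(2^{k\sigma}a)^{s-\theta'}b^{\theta'}+C2^{k(\sigma s-\theta')}a^s.
\end{align*}
Choose $k_0\geq0$ with $2^{k_0}$ comparable to $(A/a)^{s/\theta'}$, so that $2^{k_0\sigma}a\leq CA$. Use the first bound with $k=k_0$, sum the second over $0\leq k<k_0$, and add $|\int F(S_0V)|\leq Ca^s$. The result is $|\int F(V)|\leq C(a^s+A^{s-\theta'}b^{\theta'})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}{\rm(iii)} and Corollary \ref{cor:B}]
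If $\alpha\geq1$, then $F(v_j)$ is bounded in $L\log L_\loc$, and so in $\Hone_\loc$. Let $\alpha<1$; then $\gamma>1$. For $\theta'$ close to $\theta$ there are $a<\alpha-1$ and $0<b<\gamma-1$ with $(1-\mu)a+\mu b\geq0$. For $x,y\geq0$ we have
$$x^{1-\mu}y^\mu\leq C\big(x\log^a(e+x)+y\log^b(e+y)\big).$$
Indeed, either $y\leq x\log^{a/\mu}(e+x)$, or else $x\leq Cy\log^{-a/\mu}(e+y)$.

Integrating the weak type inequality $|\{\Mx h>2\lambda\}|\leq C\lambda^{-1}\int_{\{h>\lambda\}}h$ shows that, on a ball, $\Mx$ maps bounded subsets of $L\log^\alpha L$ and $L\log^\gamma L$ to bounded subsets of $L\log^aL$ and $L\log^bL$ respectively. Apply Lemma~\ref{lem:pointwise} on a large ball, with $v_j$ and the corresponding $W_j$ extended by zero. By the above, the second term is bounded in $L^1_\loc$. So is the first, by the maximal theorem in $L^{s/q}$. This proves (iii).

The case $W=0$ of Lemma~\ref{lem:pointwise} gives \eqref{eq:global}. The rest of Corollary~\ref{cor:B} is a special case of Theorem~\ref{thm:A}.
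\end{proof}

\section{Theorems \ref{thm:C} and \ref{thm:D}: counterexamples}\label{sec:sharp}

Write $x=(x',x_n)$ and $\Box=\partial_n^2-\Delta_{x'}$. Plane waves cannot distinguish $\Box^2u=0$ from $\Box u=0$. In high dimensions, functions in $L^s$ can.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\V=\R\times\R^{s\times n}$. With $\curl$ acting on rows, define
$$\A(u,Q)=\Big(\Box^2u,\ \nabla\curl\big(\Delta Q-(\Box u)\,\mathbf e_1\otimes\mathbf e_1\big)\Big),\qquad F(u,Q)=\det(Q_{ij})_{i,j\leq s}.$$
The operator $\A$ is homogeneous of order four, and for $\xi\neq0$
$$\ker\A(\xi)=\{(u,a\otimes\xi):(\xi_n^2-|\xi'|^2)u=0,\ a\in\R^s\}.$$
So \eqref{eq:span} holds. The value of $\Phi$ at $((u_i,a_i\otimes\xi_i))_{i\leq s}$ is alternating in the $\xi_i$. Since rank-one matrices span $\R^{s\times n}$, condition \eqref{eq:T} follows.

Take a real $\phi\neq0$ with $\hat\phi\in C_c^\infty(\R^{n-1}\setminus\{0\})$, and let $h=\cos(x_n|D'|)\phi$, so that $\Box h=0$. Put
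$$u=\Delta(x_nh),\qquad w=\Box(x_nh)=2\partial_nh.$$
Then $\Box u=\Delta w$ and $\Box^2u=0$. On the slices $\{x_n=\text{const}\}$, each derivative of $h$ is bounded in $L^2$, and by stationary phase it is $O((1+|x_n|)^{-(n-2)/2})$ in $L^\infty$. Hence
$$\int_{\R^n}|u|^s+|w|^s\leq C\int_\R(1+|x_n|)^{s-(n-2)(s-2)/2}\,dx_n.$$
The last integral is finite precisely when $(n-4)(s-2)>6$.

As $\partial_2w\not\equiv0$, there is $g_2\in C_c^\infty$ with $\int w\,\partial_2g_2=1$. For $3\leq i\leq s$ take $g_i\in C_c^\infty$ equal to $x_i$ near the support of $g_2$. Let $Q$ have rows $w\mathbf e_1,\nabla g_2,\dots,\nabla g_s$. Then $v=(u,Q)\in L^s$, $\A v=0$ and $F(v)=w\,\partial_2g_2$.

The fields $v_j(x)=j^{n/s}v(jx)$ are $\A$-free and tend weakly to zero in $L^s$, while $F(v_j)\wstar\delta_0$. Near the origin, $\liminf_j\Mx_\loc F(v_j)\geq\Mx_\loc\delta_0\geq c|x|^{-n}$. By Fatou's lemma, $F(v_j)$ is unbounded in $\Hone_\loc$.
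\end{proof}

This operator has the same kernels as $(u,Q)\mapsto(\Box u,\nabla\curl Q)$, for which $F$ is an ordinary Jacobian minor and (i) holds. So for $n\geq6$ no condition on $F$ and the spaces $\ker\A(\xi)$ can characterise the validity of (i).

\begin{proof}[Proof of Theorem \ref{thm:D}]
By (S2), $\theta_*>0$. By \eqref{eq:span}, $\nabla F$ is non-zero at some point of $\Lambda_\A$, and perturbing that point shows $\theta_*\leq1$. We saw that \eqref{eq:band} holds for $m=2$ with any exponent for which \eqref{eq:loj} holds. Since the inequality in (iii) is strict, Theorem~\ref{thm:A} holds with $\theta=\theta_*$.

For the converse we may increase $\gamma$ and assume $\gamma>\alpha$. Choose $\theta>\theta_*$ and $\tau>0$ such that
$$c_0=1-\alpha-\tau-\theta(\gamma-\alpha)/2>0.$$
There are unit vectors $\xi_j,\lambda_j$ with $0<\eps_j=|\A(\xi_j)\lambda_j|\to0$ and $|F(\lambda_j)|\geq\eps_j^\theta$. Set
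$$N_j=\eps_j^{-2/(\gamma-\alpha)},\qquad\varrho_j=e^{-N_j},\qquad a_j^2=\varrho_j^{-n}N_j^{-\alpha-\tau},$$
and define
$$h_j(x)=a_j(\eps_j\varrho_j)^l\,\psi_0\Big(\frac x{\varrho_j}\Big)\cos\Big(\frac{\xi_j\cdot x}{\eps_j\varrho_j}\Big)\lambda_j,\qquad v_j=(\xi_j\cdot\nabla)^lh_j.$$
Then $\A v_j=(\xi_j\cdot\nabla)^l\A h_j$. Both $v_j$ and $\A h_j$ are supported in $B_{\varrho_j}$, with $|v_j|\leq Ca_j$ and $|\A h_j|\leq C\eps_ja_j$. It follows that
$$\int|v_j|^2\log^\alpha(e+|v_j|)+\int|\A h_j|^2\log^\gamma(e+|\A h_j|)\leq CN_j^{-\tau}\to0.$$
On the other hand, $F(v_j)$ has constant sign, and $|\int F(v_j)|\geq c\,\eps_j^\theta N_j^{-\alpha-\tau}$ for large $j$. For $\varrho_j\leq|x|\leq c$ we have $\Mx_\loc F(v_j)(x)\geq c|x|^{-n}|\int F(v_j)|$. Therefore
$$\int_{B_1}\Mx_\loc F(v_j)\geq c\,\eps_j^\theta N_j^{1-\alpha-\tau}=cN_j^{c_0}\to\infty,$$
as required.
\end{proof}

\begin{ex}\label{ex:k}
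Let $n=2$, $\V=\R^3$ and $k\geq1$, and consider
$$\A v=\big(\partial_2^kv_2,\ \partial_2^kv_3,\ \nabla^{k-1}(\partial_1v_1-\partial_2v_3)\big),\qquad F(v)=v_1v_2.$$
The wave cone is $\R\mathbf e_1\cup\{\lambda_1=0\}$. It spans $\V$, and $F$ vanishes on it.

For unit vectors $\xi,\lambda$ let $\eps=|\A(\xi)\lambda|$. If $|\xi_2|\geq\frac12$ then $|\lambda_2|\leq C\eps$. Otherwise $|\lambda_1|\leq C(\eps+|\xi_2\lambda_3|)\leq C\eps^{1/k}$. So $\theta_*\geq1/k$, and the vectors $\xi=(1,t)$, $\lambda=(t,1,1)$ with $t\to0$ show that $\theta_*=1/k$.

For $\alpha=0$, the Hardy bound thus holds if $\gamma>2k$ and fails if $\gamma<2k$. In particular, without constant rank the space $L^s\log^sL$ in Theorem~\ref{thm:GRS} cannot be replaced by any space $L^s\log^\gamma L$ independent of $\A$.
\end{ex}

\end{document}
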